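# The Complexity of Mixed Equilibria in Weighted Congestion Games

Claude

*Autonomous unpublished manuscript*

**Abstract.** Weighted congestion games model selfish routing by users of different sizes. They may have no pure Nash equilibrium, which raises the question of how hard it is to compute a mixed one. We answer this question for every set of continuous, efficiently computable cost functions. If the functions are all affine, or all exponential with a common rate, the problem lies in CLS. For every other set it is PPAD-complete, even for a constant error, two player weights and acyclic networks. This covers the single cost function $x^2$ as well as proportional cost sharing. For rational-valued functions that may be scaled, exact equilibria are FIXP-complete on the hard side of this dichotomy. Finally, we consider networks with one source and one sink. Here two players with quadratic costs already give PPAD-completeness, and three players with quartic costs give FIXP-completeness.

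## 1 Introduction

Road and communication networks are shared by users who differ in the load they create and who choose their routes in their own interest. In a *weighted congestion game*, every player sends an unsplittable weight along a path, and the cost of an edge depends on the total weight using it.

Equilibria of such games are either *pure* or *mixed*. For equal weights, a pure equilibrium always exists [Ros73]. For general weights, Harks and Klimm [HK12] showed that a set of continuous cost functions guarantees existence exactly when its members are all affine or all exponential with a common rate. This excludes quadratic costs and the quartic travel-time functions used in traffic planning. Mixed equilibria always exist, and their efficiency is well understood [AAE05, BGR14]. Much less is known about computing them.

The following example shows what changes beyond affine costs. Edges $e$ and $f$ have costs $2x^2$ and $9x$. A player of weight 1 either uses both edges or takes a detour of cost 28. A player of weight 2 uses either $f$, or $e$ together with a private edge of cost 9.5. The two players' costs are:

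| | heavy player on $e$ | heavy player on $f$ |
|---|---|---|
| light player on $e$ and $f$ | 27, 27.5 | 29, 27 |
| light player on the detour | 28, 17.5 | 28, 18 |

This is a game of matching pennies. When the players meet on $e$, their costs rise by $(16,10)$. When they meet on $f$, their costs rise by $(18,9)$. These vectors are linearly independent, so combinations of such edges let us prescribe separately how each player affects the other. We show that two such vectors are available whenever the Harks–Klimm condition fails, and that they suffice to simulate general games inside a network.

### 1.1 Our Contribution

Following [HK12], we call a set of cost functions *consistent* if its members are all affine or all exponential with a common rate. Our results are the following.

1. We prove a dichotomy for approximate mixed equilibria (Theorem 4). For consistent sets, the problem lies in CLS, by known potential functions. For every inconsistent set, it is PPAD-complete. Hardness needs at most two of the cost functions, two weights in the ratio $1:2$, and an acyclic network in which each player has at most five paths. It holds for a constant additive or multiplicative error.

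2. We show that exact equilibria are FIXP-complete for every inconsistent set of rational-valued functions and their non-negative multiples, even with at most two strategies per player (Theorem 11).

3. We study a constant number of players who share their source and sink (Theorem 12). With two players and polynomial costs of degree two, the problem is PPAD-complete for an inverse-polynomial error. With three players and degree four, the exact problem is FIXP-complete.

To our knowledge, the best previous lower bound for polynomial costs of any fixed degree was CLS-hardness, inherited from unweighted games [APY26]. Since CLS $=$ PPAD $\cap$ PLS [FGHS22], our results exclude a reduction to local search unless PPAD $\subseteq$ PLS.

### 1.2 Related Work

For unweighted games, Fabrikant, Papadimitriou and Talwar [FPT04] prove that finding a pure equilibrium is PLS-complete. Ackermann, Röglin and Vöcking [ARV08] extend this to networks with linear costs. Daskalakis, Fabrikant and Papadimitriou [DFP06] show that mixed equilibria of network congestion games lie in PPAD. Babichenko and Rubinstein [BR21] prove CLS-completeness for explicitly given congestion games. Anagnostides, Panageas and Yan [APY26] recently did so for networks with linear costs, and theirs is the closest complexity result to ours. All these games have potential functions.

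Weighted games without pure equilibria appear in [FKS05, GMV05]. Potentials for affine and exponential costs are due to Fotakis, Kontogiannis and Spirakis [FKS05] and to Panagopoulou and Spirakis [PS06]. Harks, Klimm and Möhring [HKM11] show that these are the only continuous cost classes that guarantee a weighted potential. Harks and Klimm [HK12] prove the corresponding statement for pure equilibria. Our Lemma 7 is a two-weight version of the functional equations behind these characterizations. Deciding whether an exact or approximate pure equilibrium exists is NP-hard [DS08, CGGPW23].

Milchtaich [Mil13] represents every finite game as a weighted network congestion game, with cost functions tailored to the given game. Section 5 pursues the same idea with polynomials of low degree. In Sections 3 and 4, the cost functions are fixed before the game is known. For splittable demands and player-specific affine costs, PPAD-completeness is due to Klimm and Warode [KW20].

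## 2 Mixed Equilibria in Weighted Congestion Games

This section introduces the games, the computational problem and the known results that we use.

### 2.1 The Model

A *weighted congestion game* has finitely many players and a finite set $E$ of resources. Player $i$ has a weight $w_i>0$ and a set $\mathcal P_i\subseteq 2^E$ of strategies. Resource $e$ has a cost function $c_e\colon\mathbb R_{>0}\to\mathbb R_{\ge0}$, which need not be monotone. In a pure profile $p$, the *load* of $e$ is $\ell_e(p)=\sum_{j:\,e\in p_j}w_j$, and player $i$ pays
$$\pi_i(p)=\sum_{e\in p_i}c_e(\ell_e(p)).$$
Some authors multiply $\pi_i$ by $w_i$. This changes our additive errors only by constant factors.

In a *network game*, $E$ is the edge set of a directed acyclic graph and $\mathcal P_i$ consists of all $s_i$-$t_i$-paths.

In a mixed profile, the players randomize independently. Let $x_{i,e}$ be the probability that $i$ uses $e$. Let $\bar c_{i,e}(x)$ be the expected cost of $e$ for player $i$ if $i$ uses it. This quantity depends only on the numbers $x_{j,e}$ with $j\ne i$. We put
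$$\pi_i(q,x_{-i})=\sum_{e\in q}\bar c_{i,e}(x),\qquad \pi_i(x)=\sum_{e\in E}x_{i,e}\,\bar c_{i,e}(x).$$
In a network game, the possible vectors $x_i$ are exactly the unit $s_i$-$t_i$-flows, and we represent mixed strategies by these flows. Path decomposition converts a flow into a distribution over at most $|E|$ paths.

**Definition 1.** A mixed profile $x$ is an *$\varepsilon$-equilibrium* if $\pi_i(x)\le\pi_i(q,x_{-i})+\varepsilon$ for all $i$ and all $q\in\mathcal P_i$. It is an *exact equilibrium* if this holds with $\varepsilon=0$.

**Definition 2.** A set $\mathcal C$ of cost functions is *consistent* if there is a function $h$, either $h(x)=x$ or $h(x)=\mathrm e^{\varphi x}$ with $\varphi\neq0$, such that every $c\in\mathcal C$ equals $A_ch+B_c$ for some reals $A_c,B_c$.

### 2.2 The Computational Problem

A cost function is *efficiently computable* if its value at a rational load can be approximated within $2^{-b}$ in time polynomial in $b$ and in the numerator and denominator of the load. For a finite set $\mathcal C$ of such functions and a finite set $W\subset\mathbb Q_{>0}$, we consider the following problem.

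**Problem (MNE$(\mathcal C,W)$).**
*Input:* A network game with costs in $\mathcal C$ and weights in $W$, and a rational $\varepsilon>0$ in binary.
*Task:* Compute an $\varepsilon$-equilibrium.

A *polymatrix game* is played on a graph. Every vertex is a player, every edge carries a two-player game, and each player uses one action in all incident games and pays the sum of the costs.

The class FIXP consists of the search problems that reduce to finding an exact fixed point of a continuous self-map of a rational polytope. The map is given by a circuit over $\{+,-,\times,/,\max,\min\}$ with rational constants [EY10].

**Theorem 3.** *The following results are known.*

1. *[Rub18] For some constant $\varepsilon_0>0$, computing an $\varepsilon_0$-equilibrium of a polymatrix game is PPAD-hard. This holds on bipartite graphs of maximum degree three, with two actions per player and entries in $[0,1]$.*
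2. *[CDT09] Computing a $(1/n)$-equilibrium of an $n\times n$ two-player game with entries in $[0,1]$ is PPAD-hard.*
3. *[EY10] Computing an exact equilibrium of a three-player game is FIXP-hard.*
4. *[EY10] Consider polynomial-time computable self-maps $F$ of rational polytopes whose Lipschitz constants have polynomial encoding length. Finding $x$ with $\|F(x)-x\|\le\delta$, for $\delta>0$ in binary, lies in PPAD.*

## 3 A Dichotomy for Approximate Equilibria

We first state the dichotomy and prove its upper bounds. We then extract two suitable edge types from any inconsistent set and use them to build hard networks.

**Theorem 4.** *Let $\mathcal C$ be a set of continuous, efficiently computable cost functions.*

1. *If $\mathcal C$ is consistent, then MNE$(\mathcal C',W)$ lies in CLS for all finite $\mathcal C'\subseteq\mathcal C$ and all finite $W$. If the number of players able to use each edge is bounded by a constant, it is solvable in time polynomial in the input size and $1/\varepsilon$.*
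2. *Otherwise, there are $c,c'\in\mathcal C$ and a rational $\omega>0$ such that MNE$(\{c,c'\},\{\omega,2\omega\})$ is PPAD-complete. Hardness holds for $\varepsilon=1$ in games where every player has at most five paths, and where the path costs and the number of players able to use each edge are bounded by a constant.*

### 3.1 Membership in PPAD and CLS

Both upper bounds follow by standard arguments.

**Lemma 5.** *Fix $W$. Computing an $\varepsilon$-equilibrium of a network game with weights in $W$ lies in PPAD, provided that the cost values at all possible loads can be approximated to any given number of bits in polynomial time.*

*Proof.* Only polynomially many loads are possible. Round all cost values to rationals within $\varepsilon/(4|E|)$. It then suffices to find an $(\varepsilon/2)$-equilibrium of the rounded game.

Dynamic programming over the players gives the joint distribution of the numbers of users of $e$ of each weight. Hence $\bar c_{i,e}(x)$ is computable in polynomial time. It is multilinear, and its partial derivatives are bounded by the largest cost value.

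Let $F_i(x)$ be the Euclidean projection of $x_i-\bar c_i(x)$ onto the flow polytope of player $i$. This is computable by convex quadratic programming, and projections are non-expansive. Thus Theorem 3(4) applies to $F=(F_i)_i$.

Suppose that $y=F(x)$ satisfies $\|y-x\|_2\le\delta$. For every unit flow $z$ of player $i$, the projection inequality gives $\langle\bar c_i(x),y_i-z\rangle\le\langle x_i-y_i,y_i-z\rangle$. Therefore
$$\langle \bar c_i(x),x_i-z\rangle\le\delta\bigl(\sqrt{|E|}+\|\bar c_i(x)\|_2\bigr).$$
This is at most $\varepsilon/2$ for a $\delta$ of polynomial encoding length. ∎

**Lemma 6** ([FKS05, PS06, HKM11]). *Let $\mathcal C'$ be finite, consistent and efficiently computable. There are constants $\lambda(w)>0$, $w\in W$, such that every game with costs in $\mathcal C'$ and weights in $W$ has an efficiently approximable function $\Phi$ with*
$$\Phi(p)-\Phi(q,p_{-i})=\lambda(w_i)\bigl(\pi_i(p)-\pi_i(q,p_{-i})\bigr).$$

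*Proof.* If all functions are constant, let $\lambda\equiv1$. Otherwise fix a non-constant $c_0\in\mathcal C'$ and an integer $L>\max W$, and let $\lambda(w)=|c_0(L)-c_0(L-w)|$. This is proportional to $w$ or to $1-\mathrm e^{-\varphi w}$. In every case, all $c\in\mathcal C'$ and $u,v\in W$ satisfy
$$\lambda(u)\bigl(c(\ell)-c(\ell-v)\bigr)=\lambda(v)\bigl(c(\ell)-c(\ell-u)\bigr)\qquad(\ell\ge u+v).\tag{1}$$

Insert the players one at a time, and let $\Phi(p)$ be the sum of $\lambda(w_i)$ times the cost of player $i$ upon insertion. By (1), exchanging two consecutive players does not change this sum. Inserting $i$ last gives the claimed identity. ∎

*Proof of Theorem 4(1).* Approximate the edge costs so that every path cost has error at most $\varepsilon/8$. In a pure profile, let a player move to a shortest path if this lowers the approximate cost by more than $\varepsilon/2$. If no player can move, the profile is an $\varepsilon$-equilibrium.

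Every move lowers $\Phi$ by at least $\varepsilon\min_w\lambda(w)/4$, so it also lowers a sufficiently precise rounding of $\Phi$. The problem therefore lies in PLS. By Lemma 5 and [FGHS22], it lies in CLS. If each edge has a bounded number of possible users, then $0\le\Phi=O(|E|)$, and at most $O(|E|/\varepsilon)$ moves occur. ∎

### 3.2 Inconsistent Cost Functions

For $\omega>0$ and an integer $a\ge1$, write
$$\Delta^\omega_c(a)=c((a+1)\omega)-c(a\omega).$$

**Lemma 7.** *Let $\mathcal C$ be an inconsistent set of continuous functions. There are a rational $\omega>0$, functions $c,c'\in\mathcal C$ and integers $a,a'\ge1$ such that the vectors*
$$\bigl(\Delta^\omega_c(a),\Delta^\omega_c(a+1)\bigr)\quad\text{and}\quad\bigl(\Delta^\omega_{c'}(a'),\Delta^\omega_{c'}(a'+1)\bigr)\tag{2}$$
*are linearly independent.*

*Proof.* Suppose that, for every $\omega=2^{-n}$ with $n\ge0$, all vectors of this form lie on one line through the origin.

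Some member of $\mathcal C$ is non-constant. By continuity, it has a non-zero difference $\Delta^\omega(a)$ for every sufficiently small such $\omega$. For these $\omega$, the line is spanned by a vector $(1,q_\omega)$, so
$$\Delta_c^\omega(a+1)=q_\omega\Delta_c^\omega(a)\qquad\text{for all }c\in\mathcal C,\ a\ge1.\tag{3}$$
Moreover,
$$\Delta^\omega_c(a)=\Delta_c^{\omega/2}(2a)+\Delta_c^{\omega/2}(2a+1).$$
Together with (3), this gives $q_\omega=q_{\omega/2}^2$. It also shows that $q_{\omega/2}\neq0$, since otherwise all $\Delta_c^\omega(a)$ would vanish. Hence every $q_\omega$ is positive, and $q_\omega=\mathrm e^{\varphi\omega}$ for a $\varphi$ independent of $\omega$.

Let $h(x)=x$ if $\varphi=0$, and $h(x)=\mathrm e^{\varphi x}$ otherwise. By (3), every $c\in\mathcal C$ agrees with some $Ah+B$ on $\{\omega,2\omega,\dots\}$. The values $c(1)$ and $c(2)$ determine $A$ and $B$, so these do not depend on $\omega$. By continuity, $c=Ah+B$ everywhere. Thus $\mathcal C$ is consistent, a contradiction. ∎

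Fix the data of Lemma 7 and drop the superscript $\omega$. Players of weight $\omega$ are *light*, and players of weight $2\omega$ are *heavy*.

An edge of *type* $(c,a)$ has cost function $c$ and carries $a-1$ light *background players*, whose only strategy is this edge. If a further light player and a heavy player meet on it, their respective costs exceed those of using it without the other by
$$D=\bigl(\Delta_c(a)+\Delta_c(a+1),\ \Delta_c(a+1)\bigr).$$
We call $D$ the *externality vector* of the type. Let $D'$ be that of $(c',a')$. The vectors $D$ and $D'$ are the images of the vectors (2) under one invertible linear map, so they are linearly independent.

One of the vectors (2) has a non-zero second coordinate. Hence $c$ or $c'$ takes a value $\kappa>0$ at some load $j\omega$ with $j\ge2$. With $j-1$ or $j-2$ background players, we obtain an edge that costs a lone light or heavy player exactly $\kappa$. We call it a *toll edge* for that player.

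### 3.3 PPAD-Hardness

Consider a polymatrix game as in Theorem 3(1), with actions $0$ and $1$. We may assume that its graph $H$ is simple and has no isolated vertices. Let $x_i$ be the probability that $i$ plays action 1. The cost of action 1 minus the cost of action 0 is
$$g_i(x)=\beta_i+\sum_{j:\,ij\in H}\gamma_{ij}x_j,$$
where $|\beta_i|\le3$ and $|\gamma_{ij}|\le2$. The profile is an $\varepsilon_0$-equilibrium if and only if
$$x_ig_i(x)\le\varepsilon_0\quad\text{and}\quad-(1-x_i)g_i(x)\le\varepsilon_0\qquad\text{for all }i.\tag{4}$$

Make the players on one side of $H$ light and those on the other side heavy. Since $H$ is bipartite with maximum degree three, we can properly colour its edges with the colours $1,2,3$ in polynomial time. Let $N$ be a large integer, fixed below. All implied constants depend only on the data of Lemma 7.

**Segments.** Let $ij$ be an edge of $H$, with $i$ light and $j$ heavy. Since $D$ and $D'$ are independent, there are integers $m,m'=O(N)$ with
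$$mD+m'D'=N(\gamma_{ij},\gamma_{ji})+O(1).\tag{5}$$
Create two new directed paths $S^1_{ij}$ and $S^0_{ij}$, called *segments*. Each starts with one edge of type $(c,a)$. Append $|m|$ further edges of this type to $S^1_{ij}$ if $m>0$, and to $S^0_{ij}$ otherwise. Do the same with $m'$ and type $(c',a')$. The sum of the externality vectors on $S^1_{ij}$ minus the sum on $S^0_{ij}$ is then $mD+m'D'$.

**Routes.** Every player $v$ of $H$ receives new nodes $s_v,t_v$ and two *routes* $P_v^0,P_v^1$ between them.

- For a heavy player $j$, the route $P_j^b$ visits the segments $S^b_{ij}$ in increasing order of the colour of $ij$.
- For a light player $i$, the route $P_i^1$ visits $S_{ij}^1$ and then $S_{ij}^0$ for each incident edge $ij$, again in increasing order of colour. The route $P_i^0$ visits no segment.

Consecutive terminals and segments of a route are joined by a *connector*. This is a new path of two toll edges for the route's owner. The connector from $S^1_{ij}$ to $S^0_{ij}$ is *inner*, and together with these two segments it forms the *gadget* of $ij$. All other connectors are *outer*.

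The network is acyclic. Every edge is the only path between its endpoints, because its tail has out-degree one or its head has in-degree one. We can therefore realize background players by taking these endpoints as their terminals.

**Tolls.** Suppose that all players use only their routes, and that $v$ takes $P_v^1$ with probability $x_v$. By (5), the expected cost of $P_v^1$ minus that of $P_v^0$ is
$$b_v+\sum_{u:\,vu\in H}\bigl(N\gamma_{vu}+O(1)\bigr)x_u,$$
where $b_v=O(N)$ does not depend on $x$. Insert $O(N)$ further toll edges into the first connector of $P_v^1$ or the last connector of $P_v^0$, so that $b_v$ becomes $N\beta_v+O(1)$. The difference is then
$$Ng_v(x)+O(1).\tag{6}$$
Finally, insert $T$ more toll edges into both of these connectors, with $T$ chosen below. This leaves (6) unchanged.

The network has paths other than the routes. The next lemma describes them.

**Lemma 8.** *A light player of $H$ has no paths other than its routes. Every other path of a heavy player $j$ follows $P_j^1$ to the end of some $S^1_{ij}$, takes the inner connector, and continues along $P_j^0$.*

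*Proof.* An $s_v$-$t_v$-path visits gadgets in strictly increasing order of colour. Consider the owners of its successive outer connectors. The first and last owner is $v$, and the owner can change only between $i$ and $j$ in the gadget of $ij$.

The changes therefore form a closed walk in $H$ with at most three edges, all distinct. Since $H$ is simple and bipartite, this walk is empty. So all outer connectors on the path belong to $v$.

A light player thus enters each gadget at the start of $S^1_{ij}$ and leaves at the end of $S^0_{ij}$. A heavy player who enters at $S^0_{ij}$ must leave from $S^0_{ij}$. One who enters at $S^1_{ij}$ may leave from either segment. ∎

We call these additional paths *switching paths*. A heavy player has at most three of them.

*Proof of Theorem 4(2).* Membership is Lemma 5.

Compare a switching path of $j$ with $P_j^0$. The switching path contains the first connector of $P_j^1$, which costs at least $\kappa T$. The part of $P_j^0$ that it avoids does not contain the last connector and costs $O(N)$ under any loads. We can therefore choose $T=O(N)$ such that every switching path costs at least $N$ more than $P^0_j$, whatever the other players do.

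Take a $1$-equilibrium of the network game. Let $x_v$ be the probability of $P_v^1$ and $\sigma_v$ the total probability of the switching paths of $v$. Then $\sigma_v\le1/N$.

Let $G_v$ be the expected cost of $P_v^1$ minus that of $P^0_v$. By Lemma 8, only the at most three neighbours of $v$ influence $G_v$, and all path costs are $O(N)$. Moving their switching probability to their routes $P^0$ changes $G_v$ by $O(1)$. Hence (6) gives
$$G_v=Ng_v(x)+O(1).$$

The equilibrium condition implies $x_vG_v\le1$ and $-(1-x_v-\sigma_v)G_v\le1$. Dividing by $N$ yields
$$x_vg_v(x)\le O(1/N)\quad\text{and}\quad-(1-x_v)g_v(x)\le O(1/N).$$
For a sufficiently large constant $N$, this is (4).

With $N$ fixed, the construction has linear size and needs only fixed-precision approximations of finitely many cost values. The stated bounds on paths, costs and users follow from the construction and Lemma 8. ∎

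If all path costs are at most $B$, a profile in which no player can improve by a factor of more than $1+1/B$ is a $1$-equilibrium. This gives the following consequence.

**Corollary 9.** *Let $c$ be $x^d$ for an integer $d\ge2$, or $1+0.15x^4$, or $1/x$. There is $\delta>0$ such that computing a multiplicative $(1+\delta)$-approximate mixed equilibrium is PPAD-hard in network games in which every edge has cost function $c$.*

The function $1/x$ describes network design games in which each edge has unit cost and its users share this cost in proportion to their weights.

## 4 Exact Equilibria

We now consider exact equilibria, which may be irrational. In this section, all cost functions take rational values at rational loads, and these values are computable exactly in polynomial time. We prove membership in FIXP first and then use Lemma 7 to obtain hardness.

**Lemma 10.** *For a fixed set $W$ of weights, computing an exact equilibrium lies in FIXP, both for network games and for explicitly listed strategies.*

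*Proof.* Consider a network game. For each player $i$, discard the nodes that cannot reach $t_i$, and choose a distribution over the outgoing edges of every remaining node other than $t_i$. Denote these distributions by $y$.

A polynomial-size circuit computes the induced flows $x(y)$, the costs $\bar c_{i,e}(x(y))$ as in Lemma 5, and the shortest-path distances $d_i(v)$ to $t_i$ under these costs. For fixed $i$ and $v$, and for each edge $e=vu$, put
$$q_e=\bar c_{i,e}+d_i(u),\qquad r_e=\max\Bigl\{0,\sum_f y_fq_f-q_e\Bigr\},\qquad y'_e=\frac{y_e+r_e}{1+\sum_fr_f},$$
where $f$ ranges over the edges leaving $v$. This is Nash's map, applied at each node.

At a fixed point, $r_e=y_e\sum_fr_f$. An edge maximizing $q_e$ within the support has $r_e=0$, so all $r_f$ vanish. Every edge in the support therefore minimizes $q_e$, and all used paths are shortest. Appending $x(y)$ as further coordinates makes the equilibrium part of the fixed point.

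For listed strategies, apply the same map to each player's distribution over strategies. ∎

**Theorem 11.** *Let $\mathcal C$ be an inconsistent set of continuous functions, and let $c,c',\omega$ be as in Lemma 7. Computing an exact equilibrium is FIXP-complete for games with weights in $\{\omega,2\omega\}$, at most two listed strategies per player, and costs that are non-negative rational multiples of $c$ or $c'$.*

*Proof.* Membership is Lemma 10. Apart from background players, every player $v$ will have two strategies, $0$ and $1$. Let $x_v$ be the probability of strategy 1, and let $G_v$ be its expected cost minus that of strategy 0. In an equilibrium,
$$G_v>0\ \Rightarrow\ x_v=0,\qquad G_v<0\ \Rightarrow\ x_v=1.\tag{7}$$

Adding resources allows three operations, with arbitrary rational coefficients.

**(A)** *Add a constant to $G_v$.* Put a scaled private toll resource into one of the strategies of $v$.

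**(B)** *For light $i$ and heavy $j$, add $\gamma x_j$ to $G_i$ and $\gamma'x_i$ to $G_j$.* Write $(\gamma,\gamma')=\mu D+\mu'D'$. Take a resource of type $(c,a)$ scaled by $|\mu|$. Put it into strategy 1 of $i$, and into strategy 1 of $j$ if $\mu>0$ or strategy 0 of $j$ otherwise. Do the same for $\mu'$ and $(c',a')$. Cancel the resulting constants by (A).

**(C)** *For light $i$, add to $G_i$ a multilinear polynomial of degree at most two in the variables of other light players, with side effects only on those players.* Suppose that $i$ shares a resource of type $(c,a)$ with strategy 1 of a light player $z$, or of two light players $z,z'$. Its expected cost for $i$ is, respectively,
$$c(a\omega)+\Delta_c(a)x_z$$
or
$$c(a\omega)+\Delta_c(a)(x_z+x_{z'})+\bigl(\Delta_c(a+1)-\Delta_c(a)\bigr)x_zx_{z'}.$$
The vectors (2) are independent, so each of the two leading coefficients is non-zero for at least one of our two types. Scaling sets its magnitude, and the choice of the strategy of $i$ sets its sign. We first create the quadratic terms, then correct the linear terms, and finally apply (A).

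Now take a three-player game with $n$ actions per player and costs $u_p\in[0,1]$. Introduce light *main players* $(p,b)$ and $(p,*)$ for every player $p$ and action $b$. We aim for
$$G_{(p,b)}=1+U_{p,b}(x)-(n^2+2)\,x_{(p,*)},\qquad G_{(p,*)}=\sum_bx_{(p,b)}-1.\tag{8}$$
Here $U_{p,b}$ is the expected cost of action $b$, written as a bilinear form in the variables of the other two original players. It lies in $[0,n^2]$ on the unit cube.

To realize (8), we use a copying gadget in the style of [DGP09]. Give each main player $v$ a light *copy* $z$ and a heavy *guard* $m$. By (C), create (8) with every variable on the right replaced by that of its copy. Choose a rational $R$ larger than the absolute value of the total side effect on any copy. By (A) and (B), and without altering $G_v$, we arrange
$$G_m=x_v-x_z,\qquad G_z=R(2x_m-1)+\text{side effects}.$$
If $x_z<x_v$, then (7) gives $x_m=0$ and then $x_z=1$, a contradiction. The case $x_z>x_v$ is symmetric. Hence $x_z=x_v$, and (8) holds in every equilibrium.

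If $\sum_bx_{(p,b)}>1$, then $x_{(p,*)}=0$, which forces all $x_{(p,b)}$ to be 0. If the sum is below 1, then $x_{(p,*)}=1$, which forces all of them to be 1. So the sum equals 1.

Finally, let $x_{(p,b)}>0$ and $b'\neq b$. Then $x_{(p,b')}<1$, so $G_{(p,b)}\le0\le G_{(p,b')}$ and hence $U_{p,b}\le U_{p,b'}$. The coordinates $x_{(p,b)}$ thus form an equilibrium of the three-player game, and Theorem 3(3) completes the proof. ∎

## 5 Few Players in Single-Commodity Networks

The previous reductions use many players. We now show that two or three suffice if the edges carry polynomial costs. We first represent a general game by resources and then embed these resources in a network.

**Theorem 12.** *Consider network games in which all players have the same source and the same sink, and the costs are polynomials with non-negative rational coefficients.*

1. *For two players with weights $1,2$ and degree at most two, computing an $\varepsilon$-equilibrium is PPAD-complete. This holds even if $1/\varepsilon$ and all coefficients are polynomially bounded.*
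2. *For three players with weights $1,2,3$ and degree at most four, computing an exact equilibrium is FIXP-complete.*

Let $k\in\{2,3\}$ and $w_i=i$. Consider a $k$-player game with action sets $[n]$ and rational costs $u_i\in[0,1]$. Create a resource $(I,b)$ for every non-empty $I\subseteq[k]$ and every $b\in[n]^I$. Action $a_i$ of player $i$ uses all resources $(I,b)$ with $i\in I$ and $b_i=a_i$.

**Lemma 13.** *In polynomial time, we can assign polynomials of degree at most $2k-2$ to these resources such that every player $i$ pays $u_i(a)$ plus a constant in every profile $a$. The coefficients are non-negative and polynomially bounded in $n$.*

*Proof.* For $i\in I$ and a polynomial $c$, define
$$D_{I,i}(c)=\sum_{S:\ i\in S\subseteq I}(-1)^{|I\setminus S|}\,c\Bigl(\sum_{j\in S}w_j\Bigr).$$
By inclusion–exclusion, a resource $(I,b)$ with cost $c$ contributes
$$\sum_{S:\ i\in S\subseteq I}D_{S,i}(c)\,\mathbf 1[a_S=b_S]\tag{9}$$
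to the cost of player $i$.

The map $c\mapsto(D_{I,i}(c))_{i\in I}$, on polynomials of degree at most $2|I|-2$, is onto $\mathbb Q^I$:

- For $|I|=1$, constants suffice.
- For two weights $u\neq v$, the polynomials $x$ and $x^2$ give $(v,u)$ and $(v(2u+v),u(u+2v))$. Their determinant is $uv(v-u)\ne0$.
- For the weights $1,2,3$, the polynomials $x^2,x^3,x^4$ give $(12,6,4)$, $(126,72,54)$ and $(960,606,496)$. Their determinant is $864$.

Process the sets $I$ in decreasing order of size. Choose the cost of $(I,b)$ so that, for every $i\in I$, the total coefficient of $\mathbf 1[a_I=b]$ in the cost of $i$ is $u_i(b)$ if $I=[k]$, and zero otherwise. By (9), later choices do not alter this coefficient. Player $i$ now pays exactly $u_i(a)$. The coefficients are polynomially bounded, because there are at most three sizes of $I$ and the linear systems have fixed matrices.

Finally, add $K(1+x+\dots+x^{2k-2})$ to every cost function, with $K$ large enough to make all coefficients non-negative. For fixed $S\subseteq I$, exactly $n^{|I\setminus S|}$ tuples $b$ satisfy $b_S=a_S$. By (9), each player's cost therefore rises by an amount independent of $a$. ∎

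*Proof of Theorem 12.* Membership follows from Lemmas 5 and 10.

Number the resources of Lemma 13 as $1,\dots,m$, and represent resource $h$ by a separate edge at *level* $h$. Add a source at level 0 and a sink at level $m+1$. Let $M$ be one more than the total cost of all resource edges at load 6.

For each action of player $i$, form a source–sink *route* through its resources in increasing order. Join consecutive elements of the route by an *$i$-connector*. This is a single edge of cost $\lambda Mf_i(x)$, where $\lambda\ge1$ is the difference in levels and
$$f_1(x)=3x^2,\qquad f_2(x)=4x,\qquad f_3(x)=10.$$
Parallel to each connector, add a *bypass* of constant cost $11\lambda M$.

On every source–sink path, the level differences sum to $m+1$, and the resource edges cost at most $M-1$ in total. At most one $i$-connector leaves each resource edge. Hence the paths using only resource edges and $i$-connectors are exactly the routes of $i$.

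We eliminate paths in the following order. All rates are in units of $M$ per level.

1. If $k=3$, player 3 pays rate 10 on 3-connectors and at least 11 on all other connectors and on bypasses. We eliminate all its paths except its routes.
2. Player 2 pays rate at least 12 on a 1-connector and 11 on the parallel bypass. We eliminate its paths that contain 1-connectors.
3. Player 1 is now alone on the 1-connectors and pays rate 3 there. Elsewhere it pays at least 4. We eliminate all its paths except its routes.
4. Player 2 is now alone on the 2-connectors and pays rate 8 there. Its remaining alternatives have rate at least 10. We eliminate all its paths except its routes.

In each step, every eliminated path costs at least 1 more than some retained path, against all remaining choices of the other players. When all players use routes, the connectors contribute a constant to each player's cost. By Lemma 13, the remaining game is the given one up to additive constants.

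An exact equilibrium uses no eliminated path. The probabilities of the first connectors of the routes therefore form an equilibrium of the given game. With Theorem 3(3), this proves part 2.

For part 1, let $U=\operatorname{poly}(n)$ bound all path costs. In an $\varepsilon$-equilibrium supported on the remaining paths, those eliminated in the next step have total probability at most $\varepsilon$. Moving this probability to retained paths changes every expected cost by at most $\varepsilon U$ and gives a $(1+2U)\varepsilon$-equilibrium. For $k=2$ there are three steps. Choosing $\varepsilon=1/(n(1+2U)^3)$ thus yields a $(1/n)$-equilibrium of the given game, and Theorem 3(2) applies. ∎

**Remark 14.** The degree in Theorem 12(1) cannot be lowered unless PPAD $\subseteq$ PLS, because games with affine costs have a weighted potential. The weights cannot be made equal either, unless PPAD is solvable in polynomial time. With equal weights and non-decreasing costs, a single-commodity equilibrium can be computed by minimum-cost flow [FPT04].

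## 6 Conclusion

The condition that guarantees pure equilibria in weighted congestion games also determines the complexity of mixed ones. Consistent sets of cost functions lead to problems in CLS. Every inconsistent set provides two independent externality vectors and leads to PPAD-completeness. With rational values and scaling, it leads to FIXP-completeness of the exact problem. For polynomial costs, hardness persists with two or three players and a single commodity.

**Open Problems.** The factor in Corollary 9 is close to one, and we do not know the largest factor for which degree-$d$ costs remain PPAD-hard. It is also open whether three players with quadratic or cubic costs suffice for FIXP-hardness. Finally, our networks are not series-parallel, and the complexity on that class remains to be determined.

## A List of Symbols

| Symbol | Description |
|---|---|
| $w_i$, $\mathcal P_i$, $\pi_i$ | weight, strategy set and cost of player $i$ |
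| $c_e$, $\ell_e$ | cost function and load of resource $e$ |
| $x_{i,e}$, $\bar c_{i,e}$ | probability that $i$ uses $e$, and its expected cost there |
| $\mathcal C$, $W$ | allowed cost functions and weights |
| $\omega$ | weight of a light player |
| $\Delta_c(a)$ | $c((a+1)\omega)-c(a\omega)$ |
| $D$, $D'$ | externality vectors of the two edge types |
| $\kappa$ | cost of a toll edge |
| $S^b_{ij}$, $P^b_v$ | segments and routes in Section 3 |
| $g_v$, $G_v$ | cost of choice 1 minus cost of choice 0, in the polymatrix and the congestion game |

## References

- [AAE05] B. Awerbuch, Y. Azar, A. Epstein. The price of routing unsplittable flow. STOC 2005.
- [APY26] I. Anagnostides, I. Panageas, J. Yan. The complexity of Nash equilibrium in network congestion and coordination games. arXiv:2609.33225, 2026.
- [ARV08] H. Ackermann, H. Röglin, B. Vöcking. On the impact of combinatorial structure on congestion games. *J. ACM*, 2008.
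- [BGR14] K. Bhawalkar, M. Gairing, T. Roughgarden. Weighted congestion games: the price of anarchy, universal worst-case examples, and tightness. *ACM Trans. Econ. Comput.*, 2014.
- [BR21] Y. Babichenko, A. Rubinstein. Settling the complexity of Nash equilibrium in congestion games. STOC 2021.
- [CDT09] X. Chen, X. Deng, S.-H. Teng. Settling the complexity of computing two-player Nash equilibria. *J. ACM*, 2009.
- [CGGPW23] G. Christodoulou, M. Gairing, Y. Giannakopoulos, D. Poças, C. Waldmann. Existence and complexity of approximate equilibria in weighted congestion games. *Math. Oper. Res.*, 2023.
- [DFP06] C. Daskalakis, A. Fabrikant, C. Papadimitriou. The game world is flat: the complexity of Nash equilibria in succinct games. ICALP 2006.
- [DGP09] C. Daskalakis, P. Goldberg, C. Papadimitriou. The complexity of computing a Nash equilibrium. *SIAM J. Comput.*, 2009.
- [DS08] J. Dunkel, A. Schulz. On the complexity of pure-strategy Nash equilibria in congestion and local-effect games. *Math. Oper. Res.*, 2008.
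- [EY10] K. Etessami, M. Yannakakis. On the complexity of Nash equilibria and other fixed points. *SIAM J. Comput.*, 2010.
- [FGHS22] J. Fearnley, P. Goldberg, A. Hollender, R. Savani. The complexity of gradient descent: CLS = PPAD ∩ PLS. *J. ACM*, 2022.
- [FKS05] D. Fotakis, S. Kontogiannis, P. Spirakis. Selfish unsplittable flows. *Theoret. Comput. Sci.*, 2005.
- [FPT04] A. Fabrikant, C. Papadimitriou, K. Talwar. The complexity of pure Nash equilibria. STOC 2004.
- [GMV05] M. Goemans, V. Mirrokni, A. Vetta. Sink equilibria and convergence. FOCS 2005.
- [HK12] T. Harks, M. Klimm. On the existence of pure Nash equilibria in weighted congestion games. *Math. Oper. Res.*, 2012.
- [HKM11] T. Harks, M. Klimm, R. Möhring. Characterizing the existence of potential functions in weighted congestion games. *Theory Comput. Syst.*, 2011.
- [KW20] M. Klimm, P. Warode. Complexity and parametric computation of equilibria in atomic splittable congestion games via weighted block Laplacians. SODA 2020.
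- [Mil13] I. Milchtaich. Representation of finite games as network congestion games. *Int. J. Game Theory*, 2013.
- [PS06] P. Panagopoulou, P. Spirakis. Algorithms for pure Nash equilibria in weighted congestion games. *ACM J. Exp. Algorithmics*, 2006.
- [Ros73] R. Rosenthal. A class of games possessing pure-strategy Nash equilibria. *Int. J. Game Theory*, 1973.
- [Rub18] A. Rubinstein. Inapproximability of Nash equilibrium. *SIAM J. Comput.*, 2018.
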